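\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Rad}{\mathcal R}
\newcommand{\I}{\mathcal I}
\newcommand{\one}{\mathbf 1}
\newcommand{\sfC}{\mathsf C}
\newcommand{\sfD}{\mathsf D}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\diag}{diag}

\title{Range and kernel of Radon transforms between flag manifolds of the general linear group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

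\begin{abstract}
We study the Radon transform between two arbitrary partial flag manifolds of $GL_n$ over a local field. We show that its range is isomorphic to the space of all smooth functions on a third flag manifold, whose type we compute. Over $\R$ and $\C$ we characterize the range by an explicit system of Capelli operators, and the kernel by the transpose of such a system, both for smooth functions and for distributions. We also obtain the rank of the incidence matrix between flags of any two types over a finite field. These results extend the classical theorems on pairs of Grassmannians.
\end{abstract}

\section*{Introduction}

Let $\F$ be a local field, $G=GL_n(\F)$, and let $K$ be $O(n)$, $U(n)$ or $GL_n$ of the ring of integers, according to $\F$. Take two block upper triangular parabolic subgroups $P$ and $Q$, and set $X=G/P$, $Y=G/Q$. A flag in $X$ and a flag in $Y$ are \emph{incident} if their union is a flag. Averaging over incident flags gives the Radon transform
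$$
\Rad:C^\infty(X)\to C^\infty(Y),\qquad \Rad f(k)=\int_{K\cap Q}f(kh)\,dh\quad(k\in K).
$$
The basic problem of integral geometry in this setting is to find the range and the kernel of $\Rad$.

For two Grassmannians the answer is known (see e.g.\ John \cite{John}, Gelfand-Graev-Ro\c su \cite{GGR}, Grinberg \cite{Grinberg}, Oshima \cite{Osh1}, Kakehi \cite{Kakehi}, and Kantor \cite{Kantor} for finite fields). The transform is then injective or surjective, and its range is defined by determinantal equations. Marastoni-Tanisaki \cite{MT} considered arbitrary pairs of parabolic subgroups of a complex reductive group, using the $\mathcal D$-module approach of D'Agnolo-Schapira \cite{DS}. The transform $\Rad$ corresponds to their extremal case. To this case they attached a morphism $\Phi$ of $\mathcal D$-modules, whose kernel consists of the differential equations satisfied by the transform, and they asked for a description of this kernel. To my knowledge no range theorem has been available for general $P$ and $Q$.

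Our aim is to solve the range and kernel problems for all pairs $(P,Q)$ in $GL_n$. The group $P$ divides $\{1,\dots,n\}$ into intervals, called $P$-blocks, and so does $Q$. Define $\nu=(\nu_1,\nu_2,\dots)$ by
\begin{equation}\label{eq:nu}
\nu_1+\cdots+\nu_j=\max\sharp(B_1\cup\dots\cup B_j),
\end{equation}
where each $B_i$ runs over the $P$-blocks and the $Q$-blocks. This is a partition of $n$. Let $X_\nu$ be the flag manifold with block sizes $\nu$.

\begin{theorem}\label{thm:A}
Let $\F$ be any local field.
\begin{itemize}
\item[\rm(i)] The range of $\Rad$ is closed, and is isomorphic to $C^\infty(X_\nu)$ as a $K$-module. More precisely, $\Rad$ is a morphism of degenerate principal series of $G$, and its range is isomorphic to a full degenerate principal series whose block sizes are the $\nu_i$ in some order.
\item[\rm(ii)] $\Rad$ is injective (resp.\ surjective) if and only if $\nu$ is the list of sizes of the $P$-blocks (resp.\ $Q$-blocks), up to order.
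\item[\rm(iii)] The incidence matrix between the flags of type $P$ and those of type $Q$ in $\F_q^n$ has rank $[n]_q!/\prod_i[\nu_i]_q!$ over $\C$.
\end{itemize}
\end{theorem}

To state the equations we need some notation. A \emph{cell} is a nonempty intersection of a $P$-block and a $Q$-block. Going from left to right, attach to each cell an interval of integers of the same size. Place it immediately above the previous interval if the two cells lie in the same $Q$-block, and immediately below otherwise. The cells of any block then fill an interval. Let $\Delta_1,\dots,\Delta_m$ be the intervals of the $Q$-blocks, let $t_l=\max\Delta_l$, and set $N_l=\sharp\Delta_1+\dots+\sharp\Delta_{l-1}$. We identify $C^\infty(Y)$ with the space of smooth functions on $G$ satisfying
\begin{equation}\label{eq:series}
f(gq)=f(g)\prod_l|\det q_l|^{t_l+N_l}\qquad(q\in Q),
\end{equation}
where the $q_l$ are the diagonal blocks of $q$ and $|\cdot|$ is the normalized absolute value.

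We call $\Delta_l$ \emph{simple} if its block is a single cell, and \emph{compound} otherwise. A \emph{break} is a place where a $P$-block and a $Q$-block both end. A \emph{bridge} is a quadruple $(i,j,b,a)$ of integers, with $1\le i<j\le m$, $b<a$ and no break between $\Delta_i$ and $\Delta_j$, such that
\begin{itemize}
\item $\Delta_i$ contains $a$ but not $b$, and $\Delta_j$ contains $b$ but not $a$;
\item for $i<l<j$, the interval $\Delta_l$ contains both $a$ and $b$ if it is compound, and neither if it is simple.
\end{itemize}
Let $r$ be the number of compound $\Delta_l$ with $i<l<j$.

Assume that $\F=\R$ or $\C$. The matrix units $e_{\alpha\beta}$ act on functions on $G$ by right differentiation. For $\F=\C$ there are a holomorphic and an antiholomorphic action, and every equation below is imposed for both. To a bridge we attach the operators
\begin{equation}\label{eq:system}
\frac{d^r}{dz^r}\Big|_{z=a}\ \sum_{\sigma\in\mathfrak S_k}\sgn(\sigma)\prod_{\mu=1}^k
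\bigl(e_{\alpha_{\sigma(\mu)}\beta_\mu}-(z+N_i+\mu-1)\delta_{\alpha_{\sigma(\mu)}\beta_\mu}\bigr).
\end{equation}
Here $k=N_{j+1}-N_i-(a-b)$, the sequences $\alpha$ and $\beta$ run over the increasing $k$-tuples in $\{N_i+1,\dots,N_{j+1}\}$, and the product is ordered from left to right. Taken over all bridges, these operators form a $G$-equivariant differential operator $\sfD$ from $C^\infty(Y)$ to the sections of a vector bundle $\mathcal E$. Exchanging $P$ and $Q$ we get $\sfD'$ and $\mathcal E'$ on $X$.

\begin{theorem}\label{thm:B}
Let $\F=\R$ or $\C$.
\begin{itemize}
\item[\rm(i)] A smooth function on $Y$ is in the range of $\Rad$ if and only if it is annihilated by the operators \eqref{eq:system} of all bridges.
\item[\rm(ii)] The sequence
$$
C^\infty(X,\mathcal E'^*)\xrightarrow{\ {}^t\sfD'\ }C^\infty(X)\xrightarrow{\ \Rad\ }C^\infty(Y)\xrightarrow{\ \sfD\ }C^\infty(Y,\mathcal E)
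$$
is exact, and so is the corresponding sequence of distributions.
\end{itemize}
\end{theorem}

In particular $\Ker\Phi$ is a complete system of range conditions, and it consists of exactly the operators that annihilate the smooth solutions of \eqref{eq:system} (Corollary~\ref{cor:Phi}). We do not claim that the operators \eqref{eq:system} generate $\Ker\Phi$ algebraically. Other groups are not treated here. The analogous range theorem is false already for $Sp_4(\C)$ (Remark~\ref{rem:Sp}).

We use the segment notation of Zelevinsky \cite{Zel} and the description of spherical representations by nested segments (see Barbasch \cite{Bar}). We add the $Q$-blocks one at a time. At each stage the range is a product of segments, and only an irreducible factor of it interacts with the next block. This gives Theorem~\ref{thm:A}. The identifications made along the way are nonlocal, and the main point of Theorem~\ref{thm:B} is that the resulting conditions are nevertheless differential. The operators we use are Oshima's quantization \cite{Osh2} of Tanisaki's equations for conjugacy classes \cite{Tan}, applied to Levi subgroups. The range theorem for Grassmannians is an input.

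\section{Preliminaries on degenerate principal series}

\subsection{Products of segments}

A \emph{module} is a smooth admissible representation of finite length of some $GL_n(\F)$, of Casselman-Wallach type if $\F$ is archimedean. Submodules are closed and morphisms are continuous. Morphisms have closed range, and the contragredient functor is exact (see \cite[Ch.~11]{Wal}).

A \emph{segment} is a pair of integers $s\le t$, written $\Delta=(s,t]$ and regarded as the set $\{s+1,\dots,t\}$. We call $s(\Delta)=s$ its bottom and $t(\Delta)=t$ its top. For a sequence $A=(\Delta_1,\dots,\Delta_m)$ of segments, formula \eqref{eq:series} defines a module $\Delta_1\times\dots\times\Delta_m$, which we also denote by $A$. Empty segments are ignored. Up to a twist depending only on $n$, this module is obtained by normalized induction from the characters $|\det|^{-(s(\Delta_l)+t(\Delta_l)+1)/2}$. Thus $\times$ extends to an associative bifunctor on modules, exact and faithful in each variable. The \emph{content} of $A$ is the union of its terms as a multiset.

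Let $V\subset A\times B$ be a submodule, and let $N$ be the total size of $A$. The functions $h\mapsto|\det h|^{-N}f(g\diag(1,h))$, for $f\in V$ and $g\in G$, generate a submodule $U$ of $B$. We call it the \emph{tail} of $V$. It is the smallest submodule with $V\subset A\times U$.

Let $\one\in A$ be the function equal to $1$ on $K$, and $\langle A\rangle$ the submodule it generates. A morphism is \emph{unital} if it sends $\one$ to $\one$. For $s\le c\le t$ we have unital morphisms
$$
\mathrm{sp}:(s,t]\to(c,t]\times(s,c],\qquad \mathrm{me}:(s,c]\times(c,t]\to(s,t].
$$
The splitting map $\mathrm{sp}$ is the inclusion of function spaces, and the merging map $\mathrm{me}$ is the average over $K$.

We recall three standard facts.
\begin{itemize}
\item[(F1)] If $x_1\le\dots\le x_n$, then $\{x_1\}\times\dots\times\{x_n\}$ is generated by $\one$ (Kostant \cite{Kos}, Kato \cite{Kato}).
\item[(F2)] The irreducible subquotient of $A$ having a $K$-fixed vector depends only on the content of $A$.
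\item[(F3)] If one of $\Delta$, $\Delta'$ contains the other, then $\Delta\times\Delta'$ is irreducible (\cite{Zel}, Howe-Lee \cite{HL}; see Gourevitch \cite{Gou} for all local fields).
\end{itemize}

Write $\Delta\prec\Delta'$ if $s(\Delta)<s(\Delta')$ and $t(\Delta)<t(\Delta')$. A sequence is \emph{descending} if $\Delta_i\prec\Delta_j$ never holds for nonempty terms with $i<j$. It is \emph{ascending} if $\Delta_j\prec\Delta_i$ never holds for such terms. It is both exactly when it is \emph{nested}, i.e.\ totally ordered by inclusion.

\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[\rm(i)] An ascending $A$ is generated by $\one$. In particular there is at most one unital morphism from $A$ to a given product.
\item[\rm(ii)] If $B$ is descending, then $\langle B\rangle$ is irreducible.
\item[\rm(iii)] If $A$ is ascending, $B$ is descending and their contents agree, then there is a unital morphism $A\to B$.
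\end{itemize}
\end{lemma}
\begin{proof}
We show by induction on $n$ that an ascending $A$ is a unital quotient of a module as in (F1). Among its nonempty terms with the smallest bottom $s$, choose one with the smallest top $t$. It is nested with each term preceding it, so by (F2) and (F3) we may move it to the front. Now $(s,t]$ is a quotient of $\{s+1\}\times(s+1,t]$, and replacing $(s,t]$ by $(s+1,t]$ leaves the sequence ascending. This proves (i).

Up to a twist, the contragredient of $B$ is obtained by changing the signs of all entries, and so it is ascending. By (i) every nonzero submodule of $B$ contains $\one$. This gives (ii), and (iii) follows from (i), (ii) and (F2).
\end{proof}

Thus a nested product $\pi$ is irreducible, and its reorderings are identified by unique unital isomorphisms. We shall make these identifications without comment. For example $\pi=(\pi-D)\times D$ for any term $D$ of $\pi$.

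We say that $\Delta$ \emph{meets} $c$ if $s(\Delta)\le c\le t(\Delta)$. Suppose that all terms of $A$ meet $c$. Pairing the $i$-th smallest bottom with the $i$-th largest top, we get a nested family $A^\natural$ with the same content. If $A$ is descending, Lemma~\ref{lem:basic} gives a unique unital embedding $A^\natural\to A$, with image $\langle A\rangle$. For two segments we have $(D,\Delta)^\natural=\{D\cup\Delta,D\cap\Delta\}$, where an empty intersection means $(c,c]$.

\subsection{Capelli operators}

In this subsection $\F=\R$ or $\C$. For $k$-tuples $\alpha$ and $\beta$ in $\{1,\dots,n\}$, with $\beta$ increasing, set
$$
\sfC_{\alpha\beta}(z)=\sum_{\sigma\in\mathfrak S_k}\sgn(\sigma)\prod_{\mu=1}^k\bigl(e_{\alpha_{\sigma(\mu)}\beta_\mu}-(z+\mu-1)\delta_{\alpha_{\sigma(\mu)}\beta_\mu}\bigr).
$$
Under $\Ad(G)$ these elements transform like the $k\times k$ minors of a matrix (see \cite{Osh2}). Let $V$ be a submodule of a product of segments, and let $0<a-b\le n$. Define $\ord_{b,a}V$ as the least order of vanishing at $z=a$ of $\sfC_{\alpha\beta}(z)f$, for $f\in V$ and $k=n-(a-b)$.

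An $\Ad(G)$-stable subspace of the enveloping algebra kills $V$ by right differentiation if and only if its antipode kills the $G$-module $V$. Hence $\ord_{b,a}V$ depends only on the isomorphism class of $V$, and it does not decrease on passing to a submodule.

We shall use the range theorem for Grassmannians in the following form (Kakehi \cite{Kakehi}; see also \cite{Osh1}).
\begin{itemize}
\item[(F4)] Let $Q$ have block sizes $(n_1,n_2)$, and let $0\le d<\min(n_1,n_2)$. Suppose that a smooth $f$ satisfying \eqref{eq:series} is killed by all minors of size $d+1$ of the matrix $(e_{\alpha\beta})_{\alpha>n_1\ge\beta}$. Then $f$ is the Radon transform of a smooth function on the Grassmannian of $d$-planes.
\end{itemize}
On such $f$ these minors agree with the determinants of vector fields on $K$ used in \cite{Kakehi}.

Part (i) of the next lemma is due to Oshima \cite{Osh2}. We include a proof in our normalization.

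\begin{lemma}\label{lem:ord}
\begin{itemize}
\item[\rm(i)] $\ord_{b,a}A$ is at least the number of terms of $A$ containing both $a$ and $b$.
\item[\rm(ii)] Let $H$ be a segment, let $B$ have total size at least $a-b$, and let $U\subset B$ be the tail of $V\subset H\times B$. Then $\ord_{b,a}U\ge\ord_{b,a}V-1$. If $a\notin H$, then $\ord_{b,a}U\ge\ord_{b,a}V$.
\item[\rm(iii)] Let $D=(b,a]$ and $\Delta\prec D$ meet a common integer. If $V\subset D\times\Delta$ and $\ord_{b,a}V\ge1$, then $V\subset\langle D,\Delta\rangle$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Write $\Delta_l=(s_l,t_l]$ for the terms of $A$, and let $L$ be the set of $l$ with $a,b\in\Delta_l$. Let $v$ be the generator of the scalar generalized Verma module whose highest weight equals $t_l+N_l+\zeta_l$ on the $l$-th block, where $\zeta_l\in\C$. For increasing $\alpha$, the element $\sfC_{\alpha\alpha}(z)$ multiplies $v$ by a product of linear factors. Suppose that $\alpha$ omits $p'$ indices before the $l$-th block and $p''$ indices up to its end. Then this block contributes the roots $x+\zeta_l$ with $s_l+p''<x\le t_l+p'$. Since $p''\le a-b$, the product is divisible by $\prod_{l\in L}(z-a-\zeta_l)$.

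Divide all $\sfC_{\alpha\beta}(z)$ by this polynomial. The coefficients of the remainders span an $\Ad$-stable space $\mathcal C$, whose part of weight zero kills $v$. If $\mathcal Cv\ne0$, it therefore contains a singular vector of lower weight. Hence $\mathcal Cv=0$ for generic $\zeta$, and so for $\zeta=0$ by continuity. Each $f\in A$ satisfies the defining relations of $v$ at $\zeta=0$.

(ii) Let $h=\sharp H$, and take $\alpha$ and $\beta$ beginning with $1,\dots,h$. If one of the first $h$ rows is used in a later column, then the factors from the later columns have a product which kills $f$: they lie in the enveloping algebra of the maximal parabolic subalgebra, and one of them lies in its nilradical. So $\sfC_{\alpha\beta}(z)f$ is $\prod_{x\in H}(x-z)$ times a Capelli operator of the second factor applied to $f$. All Capelli operators of the required size occur in this way.

(iii) Write $\Delta=(s,t]$, $n_1=a-b$, $n_2=t-s$ and $d=t-b$. Then $0\le d<\min(n_1,n_2)$ and $k=n_2$. Choose $d+1$ rows $\alpha'$ in the second block and $d+1$ columns $\beta'$ in the first. Let $\gamma_1<\dots<\gamma_e$ be the other indices of the second block, and take $\alpha=(\alpha',\gamma)$, $\beta=(\beta',\gamma)$. At $z=a$ the column $\gamma_\mu$ acts on $f$ only through its diagonal entry, by the scalar $t+n_1-(a+d+\mu)=-\mu$. Hence $\sfC_{\alpha\beta}(a)f=(-1)^ee!\,\det(e_{\alpha'\beta'})f$.

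By (F4), $V$ lies in the range of the Radon transform from the $d$-planes. This transform is the unital morphism
$$
(b,t]\times(s,a]\to(b,t]\times(t,a]\times(s,t]\to D\times\Delta .
$$
Its source is irreducible, so its range is $\langle D,\Delta\rangle$.
\end{proof}

\section{Radon transforms for flag manifolds}

\subsection{The range as a representation}\label{sec:range}

Attach segments to cells and blocks as in the Introduction. Let $\I_P$ be the product of the segments of the $P$-blocks, and set $\I_Q=\Delta_1\times\dots\times\Delta_m$. Cells go down inside a $P$-block and up inside a $Q$-block. So splitting maps embed $\I_P$ in the product of the cells, and merging maps send this product to $\I_Q$. The composite is the unital morphism $f\mapsto\int_{K\cap Q}f(\cdot\,h)\,dh$, which is $\Rad$.

At a break $\Rad$ is the product $\Rad'\times\Rad''$ of two smaller Radon transforms. In this subsection we assume that there is no break between $\Delta_1$ and $\Delta_m$.

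Let $c_l$ be the bottom of the last cell of $\Delta_l$, and $c_0$ the top of the first cell of $\Delta_1$. The first cell of $\Delta=\Delta_{l+1}$ has top $c_l$. Hence
\begin{equation}\label{eq:c}
\begin{array}{ll}
\Delta=(c_{l+1},c_l]&\text{if $\Delta$ is simple,}\\
s(\Delta)<c_l\le c_{l+1}<t(\Delta)&\text{if $\Delta$ is compound.}
\end{array}
\end{equation}

We define families of segments $\pi_l$ recursively, starting from $\pi_0=\emptyset$. If $\Delta=\Delta_{l+1}$ is simple, set $\pi'_l=\pi_l$ and
\begin{align*}
\widehat\Delta&=\Delta\cup\bigcup\{D\in\pi'_l: s(D)\ge s(\Delta)\},\\
\pi_{l+1}&=\{\widehat\Delta\}\cup\{D\in\pi'_l:s(D)<s(\Delta)\}.
\end{align*}
If it is compound, set $\pi_l'=\{D\in\pi_l:s(D)>s(\Delta)\}$ and
\begin{align*}
\widehat\Delta&=\Delta\cap\bigcap\{D\in\pi'_l: t(D)\ge t(\Delta)\},\\
\pi_{l+1}&=\{\widehat\Delta\}\cup\{D\in\pi'_l:c_{l+1}<t(D)<t(\Delta)\}.
\end{align*}
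By induction and \eqref{eq:c}, the family $\pi_l$ is \emph{strictly nested} (nested, with distinct bottoms and distinct tops), and
\begin{equation}\label{eq:meet}
s(D)\le c_l<t(D)\qquad(D\in\pi_l).
\end{equation}
The sequence $(\pi'_l,\Delta)$ is descending, since $\Delta$ has the smallest top in the simple case and the smallest bottom in the compound case. Its terms meet $c_l$, and $\pi_{l+1}$ is a subfamily of $(\pi'_l,\Delta)^\natural$.

Let $A_0$ be empty, and set
$$
A_{l+1}=A_l\times(\pi_l-\pi'_l)\times\bigl((\pi'_l,\Delta)^\natural-\pi_{l+1}\bigr).
$$
We define unital embeddings $\iota_l:A_l\times\pi_l\to\Delta_1\times\dots\times\Delta_l$ by letting $\iota_{l+1}$ be the composite of
\begin{equation}\label{eq:iota}
A_{l+1}\times\pi_{l+1}=A_l\times(\pi_l-\pi'_l)\times(\pi'_l,\Delta)^\natural\longrightarrow A_l\times\pi_l\times\Delta
\end{equation}
with $\iota_l\times1$.

For the induction we let the last $P$-block have variable length. Given a segment $\Gamma=(s,c_l]$, keep the cells of $\Delta_1,\dots,\Delta_l$ and append $\Gamma$. Regard $\Gamma$ as a new $Q$-block which lies in the same $P$-block as the preceding cell. Let $\Rad_l^\Gamma$ be the corresponding Radon transform. For $l=0$ it is the identity of $\Gamma$.

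\begin{proposition}\label{pr:range}
The range of $\Rad_l^\Gamma$ is $(\iota_l\times1)(A_l\times\langle\pi_l,\Gamma\rangle)$. In particular the range of $\Rad$ is the image of $\iota_m$.
\end{proposition}
\begin{proof}
We first note a consequence of Lemma~\ref{lem:basic}(i). Suppose that $S\cup\pi$ is nested, that $(\pi,\Gamma)$ is descending with terms meeting a common integer, and that $(S,(\pi,\Gamma)^\natural)$ is ascending. Then
\begin{equation}\label{eq:drop}
\langle S,\pi,\Gamma\rangle=S\times\langle\pi,\Gamma\rangle .
\end{equation}
Assume the statement for $l$, and let $\Delta=\Delta_{l+1}$ and $\Gamma=(s,c_{l+1}]$.

Suppose that $\Delta$ is simple. Then $\Rad_{l+1}^\Gamma=(1\times\mathrm{sp})\Rad_l^{\Delta\cup\Gamma}$. Its range corresponds under $\iota_l$ to
$$
A_l\times\langle\pi_l,\Delta,\Gamma\rangle\simeq A_l\times\langle(\pi_l,\Delta)^\natural,\Gamma\rangle .
$$
Write $(\pi_l,\Delta)^\natural=S\cup\pi_{l+1}$. The tops in $S$ do not exceed those in $\pi_{l+1}$. The smallest term of $(\pi_{l+1},\Gamma)^\natural$ is empty, because $s(\widehat\Delta)=c_{l+1}$, and the other terms have the tops of $\pi_{l+1}$. So \eqref{eq:drop} applies and gives the result.

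Suppose that $\Delta$ is compound, and put $t=t(\Delta)$. Let $\Gamma_0$ be its first cell, $\rho=(c_{l+1},t]$ its last cell, and $M$ the sequence of its other cells. Then $\Rad_{l+1}^\Gamma$ is obtained by applying $\Rad_l^{\Gamma_0}\times1_M$, splitting $(s,t]$ into $\rho\times\Gamma$, and merging $\Gamma_0\times M\times\rho$ to $\Delta$. The bottoms in $\pi_l-\pi'_l$ are at most those in $(\pi'_l,\Gamma_0)$. Hence \eqref{eq:drop} gives
$$
\langle\pi_l,\Gamma_0\rangle=(\pi_l-\pi_l')\times\langle\pi'_l,\Gamma_0\rangle .
$$
It remains to find the image $V$ of $\langle\pi'_l,\Gamma_0\rangle\times M\times(s,t]$ in $\pi'_l\times\Delta\times\Gamma$.

Set $\Delta^-=(s(\Delta),c_{l+1}]$. The sequence $((\pi'_l,\Gamma_0)^\natural,M)$ is ascending, so its image in $\pi'_l\times\Delta^-$ is $(\pi'_l,\Delta^-)^\natural$. Let $p$ be the number of $D\in\pi'_l$ with $t(D)\ge t$. The families $(\pi'_l,\Delta^-)^\natural$ and $(\pi'_l,\Delta)^\natural$ have the same $p$ largest terms, say $B$. Write them as $B\cup\sigma^-$ and $B\cup\sigma$. All tops in $\sigma^-$ are less than $t$, and
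$$
\sigma=\{\widehat\Delta\}\cup\{D\in\pi'_l:t(D)<t\}.
$$
The sequence $(B,\sigma^-,\rho)$ is ascending, since $\rho$ has the largest bottom. So by Lemma~\ref{lem:basic} the merging map $B\times\sigma^-\times\rho\to\pi'_l\times\Delta$ is the composite of $1_B\times(\sigma^-\times\rho\to\sigma)$ with the embedding of $B\times\sigma$. The sequence $(\sigma^-,(s,t])$ is ascending too. Therefore $V=B\times\langle\sigma,\Gamma\rangle$.

Finally, the terms of $\sigma-\pi_{l+1}$ have tops at most $c_{l+1}$. By \eqref{eq:drop} we have $\langle\sigma,\Gamma\rangle=(\sigma-\pi_{l+1})\times\langle\pi_{l+1},\Gamma\rangle$, which completes the induction.
\end{proof}

\subsection{The type of the range}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Proposition~\ref{pr:range}, applied between consecutive breaks, the range is isomorphic to a product of segments. Let $\nu'$ be the partition formed by their sizes. It does not depend on $\F$. As a $K$-module such a product is $C^\infty(X_{\nu'})$, whatever the order of its terms. We have to show that $\nu'=\nu$.

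Take $\F$ non-archimedean with residue field $\F_q$, and pass to the vectors fixed by the first congruence subgroup of $K$. We find that the range of the Radon transform over $\F_q$ is isomorphic to $\C[X_{\nu'}(\F_q)]$. Now take the vectors fixed by the Borel subgroup. Let $\mathcal H$ be the Hecke algebra of $\mathfrak S_n$, and let $\varepsilon_P$, $\varepsilon_Q$, $\varepsilon_{\nu'}$ be the idempotents given by averaging over the finite parabolic subgroups. Then
$$
\mathcal H\varepsilon_P\varepsilon_Q\simeq\mathcal H\varepsilon_{\nu'} .
$$
By Young's rule, $\nu'$ is the least label, in the dominance order, of an irreducible constituent of the right side.

The element $\varepsilon_P\varepsilon_Q$ is the uniform measure on $PQ$. This set defines a smooth Schubert variety, attached to $w=w_Pw_{P\cap Q}w_Q$, where $w_P$ denotes the longest element of the Weyl group of $P$. So $\varepsilon_P\varepsilon_Q$ is a nonzero multiple of the Kazhdan-Lusztig element $C'_w$. Let $\kappa$ be the transpose of the Robinson-Schensted shape of $w$. Then $C'_w$ acts nontrivially on the irreducible module labelled by $\kappa$, and only on modules whose labels dominate $\kappa$ (Kazhdan-Lusztig \cite{KL}, Geck \cite{Geck}). Hence $\nu'=\kappa$.

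By Greene's theorem \cite{Greene}, $\kappa_1+\dots+\kappa_j$ is the largest size of a union of $j$ decreasing subsequences of $w$. Two positions $x,y$ form an inversion of $w$ exactly when $w_Qx$ and $w_Qy$ lie in a common $P$-block or $Q$-block. Since blocks are intervals, $w_Q$ identifies the decreasing subsequences with the subsets of blocks. Thus $\kappa=\nu$, and (i) and (iii) follow.

Let $\nu(P)$ be the partition formed by the sizes of the $P$-blocks. If $\nu=\nu(P)$, then $C^\infty(X)$ and the range have the same finite $K$-multiplicities, so $\Rad$ is injective. Otherwise $\nu$ strictly dominates $\nu(P)$ by \eqref{eq:nu}, and hence $\dim X_\nu<\dim X$. The growth of the $K$-multiplicities determines the dimension, so $\Rad$ is not injective. The argument for surjectivity is the same.
\end{proof}

\section{Differential equations for the range}

\subsection{Lowering maps}

The embeddings $\iota_l$ reorder segments, and reorderings are nonlocal operators. The following notion lets us follow one segment through them.

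Write $D'\le D$ if $s(D')\le s(D)$ and $t(D')\le t(D)$. A \emph{lowering map} $A\times D\to A'\times D'$ is a composite of maps of three kinds:
\begin{itemize}
\item[(L1)] $\psi\times1:A\times D\to A'\times D$, with $\psi$ unital;
\item[(L2)] $1\times\mathrm{sp}:A\times(s,t]\to(A\times(t',t])\times(s,t']$;
\item[(L3)] $1\times\mathrm{me}:(A\times(s',s])\times(s,t]\to A\times(s',t]$.
\end{itemize}
The last factor decreases along the composite. So \emph{a lowering map with $D'=D$ is of the form $\psi\times1$}.

Let $\diamond$ denote one of the operations $\cap$, $\cup$, and $\bar\diamond$ the other. If $(D,\Delta)$ is descending and both terms meet $c$, we have the unital embedding
$$
\theta_D:(D\mathbin{\bar\diamond}\Delta)\times(D\diamond\Delta)\to D\times\Delta .
$$

\begin{lemma}\label{lem:lower}
Let $D'\le D$ be segments meeting $c$.
\begin{itemize}
\item[\rm(i)] Suppose that $(\sigma,D)$ is nested, $B$ is descending, all their terms meet $c$, and $(\sigma,D)$ and $(B,D')$ have the same content. Then there is a lowering map $\sigma\times D\to B\times D'$.
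\item[\rm(ii)] Suppose that $\Delta$ meets $c$ and $(D',\Delta)$ is descending in the sense that $D'\not\prec\Delta$. For any lowering map $\phi:A\times D\to A'\times D'$ there is a lowering map
$$
\phi':\bigl(A\times(D\mathbin{\bar\diamond}\Delta)\bigr)\times(D\diamond\Delta)\to\bigl(A'\times(D'\mathbin{\bar\diamond}\Delta)\bigr)\times(D'\diamond\Delta)
$$
with $(\phi\times1)(1\times\theta_D)=(1\times\theta_{D'})\phi'$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Set $\xi=(t(D'),t(D)]$, $\eta=(s(D'),s(D)]$ and $D''=(s(D),t(D')]$. We have $s(\xi)\ge c\ge t(\eta)$. So $(\sigma,\xi)$ is ascending and $(B,\eta)$ is descending, and their contents agree. Lemma~\ref{lem:basic}(iii) provides the middle arrow of
$$
\sigma\times D\to\sigma\times\xi\times D''\to B\times\eta\times D''\to B\times D' .
$$

(ii) Any segment between $D'$ and $D$ meets $c$ and is not $\prec\Delta$. So we may assume that $\phi$ is of one of the three kinds, and the case (L1) is clear. Put $H=D\mathbin{\bar\diamond}\Delta$ and $H'=D'\mathbin{\bar\diamond}\Delta$.

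In the case (L2), $D$ is $D'$ with a piece $\xi$ added on top. Likewise $D\diamond\Delta$ is $D'\diamond\Delta$ with a possibly empty piece $\eta$ added on top. Both pieces have bottom at least $c$. So $(H,\eta)$ is ascending and $(\xi,H')$ is descending, with the same content. Define $\phi'$ by
$$
H\times(D\diamond\Delta)\to H\times\eta\times(D'\diamond\Delta)\to\xi\times H'\times(D'\diamond\Delta).
$$
The two maps to be compared come from unital morphisms $H\times(D\diamond\Delta)\to\xi\times D'\times\Delta$. The source is nested, so they agree.

In the case (L3), $D'$ is $D$ with a piece $\xi$ added below, and $D'\diamond\Delta$ is $D\diamond\Delta$ with a piece $\eta$ added below. Both pieces have top at most $c$. So $(\xi,H)$ is ascending and $(H',\eta)$ is descending, with the same content. Define $\phi'$ by
$$
\xi\times H\times(D\diamond\Delta)\to H'\times\eta\times(D\diamond\Delta)\to H'\times(D'\diamond\Delta).
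$$
The source is ascending, so again the two maps agree.
\end{proof}

We return to the setting of \S\ref{sec:range}. For $D\in\pi_l$ set $A_l^D=A_l\times(\pi_l-D)$, and write $\iota_l^D$ for $\iota_l$ viewed as a map on $A_l^D\times D$.

\begin{proposition}\label{pr:track}
Let $D=(b,a]\in\pi_l$. There exist an index $i\le l$, segments $H_{i+1},\dots,H_l$ and unital embeddings
\begin{align*}
\psi&:A_l^D\to\Delta_1\times\dots\times\Delta_{i-1}\times H_{i+1}\times\dots\times H_l,\\
\theta&:H_{i+1}\times\dots\times H_l\times D\to\Delta_i\times\dots\times\Delta_l
\end{align*}
with the following properties.
\begin{itemize}
\item[\rm(i)] $\Delta_i$ contains $a$ but not $b$. For $i<h\le l$, the segments $\Delta_h$ and $H_h$ contain both $a$ and $b$ if $\Delta_h$ is compound, and neither if $\Delta_h$ is simple.
\item[\rm(ii)] $\iota_l^D=(1\times\theta)(\psi\times1)$.
\end{itemize}
\end{proposition}
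\begin{proof}
Call a segment \emph{positive} if it contains $a$ but not $b$. At step $h$ let $\diamond$ be $\cap$ if $\Delta_h$ is compound and $\cup$ if it is simple. Each term of $\pi_h$ is either $\Delta_h$ or of the form $D'\diamond\Delta_h$ with $D'\in\pi_{h-1}$.

Suppose that $\pi_h$ has a positive term and that $\Delta_h$ is not positive. In the compound case $\Delta_h$ contains this term, so it contains $a$, and hence also $b$. In the simple case $\Delta_h$ is contained in this term, so it contains neither $b$ nor $a$. In both cases the corresponding $D'\in\pi_{h-1}$ is positive. Start from $D\in\pi_l$ and go backwards. Since $\pi_0=\emptyset$, we reach a largest index $i\le l$ with $\Delta_i$ positive, and the assertions of (i) on the $\Delta_h$ hold. From $c_l<a$ and \eqref{eq:c} we also get, by descending induction,
\begin{equation}\label{eq:ca}
c_h<a\qquad(i\le h\le l).
\end{equation}

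Now go forwards. Set $E_i=\Delta_i$, and for $i<h\le l$ set
$$
E_h=E_{h-1}\diamond\Delta_h,\qquad H_h=E_{h-1}\mathbin{\bar\diamond}\Delta_h .
$$
By induction, using \eqref{eq:c} and \eqref{eq:ca}, each $E_h$ is positive and meets $c_h$. We have $E_{h-1}\not\prec\Delta_h$, because $s(\Delta_h)<b$ in the compound case and $t(\Delta_h)<a$ in the simple case. The assertions of (i) on the $H_h$ are clear. Composing the maps $\theta_{E_i},\dots,\theta_{E_{h-1}}$ we get embeddings
$$
\theta_h:H_{i+1}\times\dots\times H_h\times E_h\to\Delta_i\times\dots\times\Delta_h .
$$
We claim that for $i\le h\le l$ there exist $D_h\in\pi_h$ with $D_h\ge E_h$ and a lowering map
$$
\phi_h:A_h^{D_h}\times D_h\to(\Delta_1\times\dots\times\Delta_{i-1}\times H_{i+1}\times\dots\times H_h)\times E_h
$$
such that $\iota_h^{D_h}=(1\times\theta_h)\phi_h$.

For $h=i$ take $D_i=\widehat\Delta_i$, which satisfies $\widehat\Delta_i\ge\Delta_i$. By Lemma~\ref{lem:lower}(i) and uniqueness, the embedding $(\pi'_{i-1},\Delta_i)^\natural\to\pi'_{i-1}\times\Delta_i$ is a lowering map from the last factor $D_i$ to $\Delta_i$. The claim follows from \eqref{eq:iota}.

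Assume the claim for some $h<l$, and put $\Delta=\Delta_{h+1}$. Since $D_h\ge E_h$, we have $s(D_h)\ge b$ and $t(D_h)\ge a>c_{h+1}$. In particular $D_h\in\pi'_h$. By the definition of $\pi_{h+1}$, either $D_h\diamond\Delta=D_h\in\pi_{h+1}$, or $D_h\diamond\Delta\le\widehat\Delta$. Take $D_{h+1}=D_h$ or $\widehat\Delta$ accordingly. Then
$$
D_{h+1}\ge D_h\diamond\Delta\ge E_{h+1}.
$$
The sequence $B=(\pi'_h-D_h,\ D_h\mathbin{\bar\diamond}\Delta)$ is descending, since its last term has the smallest bottom or the smallest top. Lemma~\ref{lem:lower}(i), with $c=c_h$, gives a lowering map
$$
\chi:\bigl((\pi'_h,\Delta)^\natural-D_{h+1}\bigr)\times D_{h+1}\to B\times(D_h\diamond\Delta).
$$
By uniqueness, $(1\times\theta_{D_h})\chi$ is the embedding of $(\pi'_h,\Delta)^\natural$ in $\pi'_h\times\Delta$. Apply Lemma~\ref{lem:lower}(ii) to $\phi_h$, again with $c=c_h$. We obtain
\begin{align*}
\iota_{h+1}^{D_{h+1}}
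&=(1\times\theta_h\times1)(\phi_h\times1)(1\times\theta_{D_h})(1\times\chi)\\
&=(1\times\theta_h\times1)(1\times\theta_{E_h})\,\phi_h'\,(1\times\chi).
\end{align*}
So we may take $\phi_{h+1}=\phi'_h(1\times\chi)$, and the claim is proved.

Since $E_l$ is positive, we have $D_l\ge E_l\ge D$. As $\pi_l$ is strictly nested, this forces $D_l=E_l=D$. Hence $\phi_l=\psi\times1$ for some $\psi$, and $\psi$ is injective because $\iota_l$ is. Take $\theta=\theta_l$.
\end{proof}

\subsection{The range theorem}

From now on $\F=\R$ or $\C$. We need one more lemma.

\begin{lemma}\label{lem:intersect}
Let $\pi$ be a strictly nested family of nonempty segments. Suppose that $(\pi,\Delta)$ is descending and that its terms meet $c$. Let $U\subset\pi\times\Delta$ be a submodule contained in $(\pi-D)\times\langle D,\Delta\rangle$ for each $D\in\pi$ with $\Delta\prec D$. Then $U\subset\langle\pi,\Delta\rangle$.
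\end{lemma}
\begin{proof}
Write $\pi=\{D_1\supset\dots\supset D_k\}$ and $D_j=(b_j,a_j]$. If $\Delta\prec D_j$, then $U$ embeds in $(\pi-D_j)\times(D_j\cup\Delta)\times(D_j\cap\Delta)$. The segments $D_1,\dots,D_{j-1}$ and $D_j\cup\Delta$ contain $a_j$ and $b_j$. So Lemma~\ref{lem:ord}(i) gives
\begin{equation}\label{eq:hyp}
\ord_{b_j,a_j}U\ge j\qquad\text{whenever }\Delta\prec D_j .
\end{equation}
We show by induction on $k$ that \eqref{eq:hyp} implies the conclusion. The case $k=0$ is trivial.

We have $U\subset D_k\times\dots\times D_2\times\langle D_1,\Delta\rangle$. This is automatic if $D_1$ and $\Delta$ are nested. Otherwise it follows from Lemma~\ref{lem:ord}(ii) and (iii), since $a_1\notin D_j$ for $j\ge2$. Set $\Delta'=D_1\cap\Delta$. Moving $D_1\cup\Delta$ to the front, we identify this product with
$$
(D_1\cup\Delta)\times D_k\times\dots\times D_2\times\Delta' .
$$
For $j\ge2$ the pair $(D_j,\Delta')$ is descending, and $\Delta'\prec D_j$ implies $\Delta\prec D_j$. By Lemma~\ref{lem:ord}(ii), the tail of $U$ satisfies \eqref{eq:hyp} for $(\pi-D_1,\Delta')$. By induction, $U$ lies in $(D_1\cup\Delta)\times\langle\pi-D_1,\Delta'\rangle$. This module is a nested product, so it is irreducible, and it contains $\one$. Hence it is $\langle\pi,\Delta\rangle$.
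\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Fix a bridge $(i,j,b,a)$. The operators \eqref{eq:system} are the $r$-th derivatives at $z=a$ of the Capelli operators of the factor $\Delta_i\times\dots\times\Delta_j$. Their span is stable under the Levi subgroup in which these blocks are joined, so they define an equivariant differential operator. By Lemma~\ref{lem:ord}(i) the derivatives of lower order vanish on all of $\I_Q$. So the equations of the bridge say that $\ord_{b,a}\ge r+1$ on this factor.

We first show that the equations are necessary. Let $l<l'$ be consecutive elements of the set formed by $i$, $j$ and the compound indices between them. The $P$-block through the last cell of $\Delta_l$, cut down to $\{N_i+1,\dots,N_{j+1}\}$, has the segment $(s(\Delta_{l'}),t(\Delta_l)]$. This segment contains $a$ and $b$, and there are $r+1$ such blocks. By Lemma~\ref{lem:ord}(i), the operators \eqref{eq:system} kill every $f\in\I_P$. Their span is stable under $\Ad(K\cap Q)$, so they kill $\Rad f$.

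Now let $V\subset\I_Q$ be the submodule of all solutions. We prove by induction on $m$ that $V$ is contained in the range. The case $m=1$ is trivial. Suppose that there is a break between $\Delta_1$ and $\Delta_m$. Write $\I_Q=\I'\times\I''$, and let $W'$ and $W''$ be the ranges of the two smaller transforms. By induction
$$
V\subset(W'\times\I'')\cap(\I'\times W'')=W'\times W'',
$$
and this is the range of $\Rad$.

So assume that there is no such break. Set $\Delta=\Delta_m$, $\pi=\pi'_{m-1}$ and $A=A_{m-1}\times(\pi_{m-1}-\pi)$. Use the bridges with $j<m$. By induction and Proposition~\ref{pr:range}, we have $V=(\iota_{m-1}\times1)V'$ for a submodule $V'\subset A\times\pi\times\Delta$. By \eqref{eq:iota} we have to show that $V'\subset A\times\langle\pi,\Delta\rangle$.

Let $D=(b,a]\in\pi$ with $\Delta\prec D$. Take $i$, $H=(H_{i+1},\dots,H_{m-1})$, $\psi$ and $\theta$ as in Proposition~\ref{pr:track}. Since $s(\Delta)<b\le c_{m-1}\le t(\Delta)<a$, the quadruple $(i,m,b,a)$ is a bridge. Let $U$ be the tail of $(\psi\times1)V'$ in $H\times D\times\Delta$. The map $\theta\times1$ identifies $U$ with the tail of $V$ in $\Delta_i\times\dots\times\Delta_m$. Hence $\ord_{b,a}U\ge r+1$.

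Exactly $r$ terms of $H$ contain $a$. By Lemma~\ref{lem:ord}(ii), the tail of $U$ in $D\times\Delta$ has $\ord_{b,a}\ge1$. By Lemma~\ref{lem:ord}(iii) it lies in $\langle D,\Delta\rangle$. Let $T=(D\times\Delta)/\langle D,\Delta\rangle$. The map $\psi\times1_T$ is injective, and it kills the image of $V'$. Therefore
$$
V'\subset A\times(\pi-D)\times\langle D,\Delta\rangle .
$$
This holds for every such $D$. Lemma~\ref{lem:intersect}, applied to the tail of $V'$ in $\pi\times\Delta$, completes the proof of (i).

With respect to the $K$-invariant measures, the transpose of $\Rad$ is the Radon transform from $Y$ to $X$. Apply (i) to the pair $(Q,P)$ and take smooth contragredients. This gives exactness at $C^\infty(X)$. All maps in the resulting sequence have closed range. So the topological dual of the sequence for $(Q,P)$ is exact as well, and this is the statement for distributions.
\end{proof}

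\section{The associated $\mathcal D$-modules and some particular cases}

\subsection{The kernel of $\Phi$}

Let $\F=\R$. Removing the absolute values in \eqref{eq:series} we get algebraic characters of $P$ and $Q$. They define line bundles $\mathcal L$ and $\mathcal L'$ on the complex flag manifolds $X_\C$ and $Y_\C$, which form an extremal case in the sense of \cite{MT}. Consider the morphism
$$
\Phi:\mathcal D\mathcal L'\to H^0(R(\mathcal D\mathcal L))
$$
of \cite[\S1.2]{MT}, where $R$ is the Radon transform of $\mathcal D$-modules. The fiber of $\mathcal D\mathcal L'$ at the base point is a generalized Verma module $U(\mathfrak g)v$. The kernel of $\Phi$ is determined by its fiber $\mathcal K\subset U(\mathfrak g)v$.

\begin{corollary}\label{cor:Phi}
\begin{itemize}
\item[\rm(i)] We have $uv\in\mathcal K$ if and only if $u$ annihilates every $f\in\I_Q$ with $\sfD f=0$.
\item[\rm(ii)] The smooth solutions of $\mathcal D\mathcal L'/\Ker\Phi$ in $\I_Q$ are exactly the Radon transforms.
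\end{itemize}
\end{corollary}
\begin{proof}
Let $S_0\subset X_\C$ be the variety of flags incident to the base point of $Y_\C$. By \cite[\S1.2]{MT} and homogeneity, the fiber of $H^0(R(\mathcal D\mathcal L))$ is $\Gamma(X_\C,\Omega_{X_\C}\otimes\mathcal L\otimes\mathcal B_{S_0|X_\C})$, and $\Phi(v)$ is the delta section along $S_0$. Restriction to real points turns these sections into functionals on $\I_P$. It commutes with $\mathfrak g$, and it sends $\Phi(v)$ to $f\mapsto\Rad f(1)$, up to a nonzero scalar. It is injective, since the leading normal symbol of a nonzero section cannot vanish on the Zariski dense set $S_0(\R)$.

Hence $uv\in\mathcal K$ if and only if $u\Rad f$ vanishes at $1$ for all $f$. By equivariance this means that $u$ kills the range of $\Rad$. Both statements now follow from Theorem~\ref{thm:B}.
\end{proof}

\begin{remark}\label{rem:Sp}
Let $G=Sp_4(\C)$, let $X$ be the Lagrangian Grassmannian and let $Y=\mathbb P^3$. Then $\Phi$ is an isomorphism by \cite[\S3.3]{MT}, so $\Ker\Phi$ imposes no condition. However, the vector representation of $SO(5)$ occurs in the functions on $Y=SO(5)/U(2)$ and not in those on $X=SO(5)/(SO(2)\times SO(3))$. So $\Rad$ is not surjective, and the analogue of Corollary~\ref{cor:Phi}(ii) fails.
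\end{remark}

\subsection{Examples}

We describe $P$ and $Q$ by their block sizes, and give the equations for $\F=\R$.

\medskip\noindent
(1) Let $P=(1,3)$ and $Q=(2,2)$. We may take $\Delta_1=(0,2]$ and $\Delta_2=(-1,1]$. The only bridge is $(1,2,0,2)$. Its system reduces to John's equation $(e_{31}e_{42}-e_{41}e_{32})f=0$.

\medskip\noindent
(2) Let $P=(3,3)$ and $Q=(2,2,2)$. Then $\nu=(3,3)$, so $\Rad$ is injective. We may take $\Delta_1=(1,3]$, $\Delta_2=(0,2]$ and $\Delta_3=(-1,1]$. The bridges are $(1,2,1,3)$, $(2,3,0,2)$ and $(1,3,1,2)$. The first two give John's equation along the two families of Grassmannians $\mathrm{Gr}(2,4)$ in $Y$. The third gives the first derivatives at $z=2$ of the Capelli minors of size $5$ of $\mathfrak{gl}_6$.

\medskip\noindent
(3) Let $P=(3,2,2)$ and $Q=(2,2,3)$. Both $X$ and $Y$ have dimension $16$, but $\nu=(3,3,1)$. So $\Rad$ is neither injective nor surjective, which never happens for Grassmannians. We have $\I_Q=(1,3]\times(0,2]\times(0,3]$. The range is isomorphic to $(0,3]\times(1,2]\times(0,3]$, and is defined by the single bridge $(1,2,1,3)$. Over $\F_q$ the incidence matrix is square of size $[7]_q!/([3]_q!\,[2]_q!\,[2]_q!)$ and has rank $[7]_q!/([3]_q!\,[3]_q!)$.

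\end{document}
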